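\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\done}{\hfill $\diamond$ \medskip}

\begin{document}
\title{Higher isoperimetric functions of systolic complexes and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in a finite dimensional systolic complex the cycles of every
dimension $k\geq 2$ satisfy a linear isoperimetric inequality. Neither
local finiteness nor a group action is assumed. This confirms the
conjecture that all higher isoperimetric functions of systolic groups are
linear. We give applications to homology at infinity and to
$\ell^p$-cohomology.
\end{abstract}

\section{Introduction}

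A simplicial complex is systolic if it is simply connected and its links
are flag and have no induced cycles of length $4$ or $5$. Such complexes
were studied by V.~Chepoi (\cite{C2}) as clique complexes of bridged
graphs, and they entered group theory through the work of T.~Januszkiewicz
and J.~\'Swi{\c a}tkowski (\cite{JS1}) and of F.~Haglund (\cite{H}).

There are systolic groups of every cohomological dimension, but in many
respects they all look two dimensional. The usual explanation is that full
subcomplexes of a systolic complex are aspherical, so that a simplicial
sphere of dimension at least two can be contracted close to itself (see
\cite{JS2}, \cite{OS}). From this D.~Osajda (\cite{O}) deduced that the
higher homotopy pro-groups at infinity of systolic groups vanish. In the
same spirit, the second isoperimetric function of a systolic group is
linear (D.~Wise \cite{W}; see also \cite{JS2}). The same was conjectured
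for all higher isoperimetric functions; see Subsection 3.1 of \cite{O}.

Asphericity gives no such control over cycles. A systolic pseudomanifold
of dimension $k+1$ contains $k$-cycles whose only filling goes arbitrarily
far from them. Moreover, cycles cannot be avoided, since for $k\geq 3$ the
$k$-dimensional Dehn function $\delta^k$ is equivalent to the function
$FV^{k+1}$ that measures fillings of arbitrary $k$-cycles. Our main result
covers all cycles. Below, $\|c\|$ is the mass ($\ell^1$-norm) of a
simplicial chain $c$.

\begin{mainthm}[Theorem \ref{main} in Section \ref{iso}]
\label{A}
For all $k\geq 2$ and $d$ there is a constant $C$ such that every
$k$-cycle $z$ in a systolic complex of dimension at most $d$ bounds a
chain $c$ with $\|c\|\leq C\|z\|$.
\end{mainthm}

The coefficients may lie in any normed abelian group. For fixed $k$ the
constant is $O(\log\log d)$. With no assumption on the dimension, integral
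$k$-cycles of mass $v$ have fillings of mass $O(v\log\log v)$. The
conjecture follows.

\begin{mainthm}[Corollary \ref{groups} in Section \ref{iso}]
\label{B}
If $G$ is a systolic group then the functions $FV^{k+1}_G$ and
$\delta^k_G$ are linearly bounded for every $k\geq 2$.
\end{mainthm}

For hyperbolic groups such bounds are due to U.~Lang (\cite{L}) and
I.~Mineyev (\cite{M}). Theorem \ref{A} is the systolic counterpart of
M.~Gromov's conjecture (\cite{G}) that a proper cocompact $CAT(0)$ space
satisfies linear isoperimetric inequalities in dimensions at least its
rank. After partial results in \cite{We} and \cite{DLPS}, among others,
those inequalities were recently proved for $CAT(0)$ spaces of finite
asymptotic Nagata dimension (\cite{Pe}) and for proper cocompact ones
(\cite{Had}). These theorems do not apply here, because systolic complexes
need not be $CAT(0)$. In fact the $CAT(0)$ version of Theorem \ref{A} is
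false: S.~Stadler (\cite{St}) constructed a $3$-dimensional $CAT(0)$ space
of asymptotic rank $2$ with no linear inequality for $2$-cycles.

Next we obtain a homological companion of Osajda's theorem. Spheres near
infinity are always inessential. Cycles near infinity may be essential,
but only if they are exponentially large.

\begin{mainthm}[Theorem \ref{infty} in Section \ref{iso}]
\label{C}
Let $X$ be a finite dimensional systolic complex and let $k\geq 2$. There
are $\varepsilon>0$ and $\lambda>1$ such that, for every set $K$ of
vertices, every integral $k$-cycle at distance greater than $t$ from $K$
and of mass less than $\varepsilon\lambda^t$ bounds in the complement
of $K$.
\end{mainthm}

Finally, real fillings can be chosen to depend linearly on the cycle, which
gives the following.

\begin{mainthm}[Theorem \ref{lp} in Section \ref{coh}]
\label{D}
For all sufficiently large $p\leq\infty$, the (unreduced)
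$\ell^p$-cohomology of a systolic group vanishes in all degrees greater
than two.
\end{mainthm}

The proof pushes a cycle towards a base vertex by the father map of a
breadth-first search, which was studied for bridged graphs by Chepoi
(\cite{C1}). The new geometric input is Lemma \ref{star}: if this map does
not collapse an edge of a combinatorial sphere, then it sends the whole
star of that edge in the sphere into one simplex. Hence after a few steps
a chain has either lost much of its mass, or lies in large pieces that can
be coned off. We choose the cone points by the method of random radii and
random orders of \cite{CKR}, with the logarithmic estimate used in
\cite{FRT}.

We do not settle the question from \cite{O} whether a closed aspherical
manifold of dimension above two can have a systolic fundamental group.

\section{Preliminaries}
\label{pre}

\subsection{Systolic complexes and groups}

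A simplicial complex is {\it flag} if every finite set of pairwise
adjacent vertices spans a simplex. It is {\it $6$-large} if it is flag and
each of its cycles of length $4$ or $5$ has a diagonal. It is {\it
systolic} if it is connected, simply connected and has $6$-large links. A
group is {\it systolic} if it acts geometrically (properly and
cocompactly) by automorphisms on a systolic complex.

From now on $X$ is a systolic complex with a base vertex $o$. We write
$u\sim v$ if $u$ and $v$ are adjacent, and we measure distances in the
$1$-skeleton. The ball $B_r$ and the sphere $S_r$ are the full
subcomplexes spanned by the vertices at distance at most $r$, respectively
exactly $r$, from $o$. For a vertex $v\in S_r$ with $r\geq 1$, let $L(v)$
be the set of its neighbors in $S_{r-1}$. We need only the following
properties (see Sections 1, 4 and 7 of \cite{JS1}, and \cite{C2},
\cite{CO}).

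\begin{fact}
\label{basic}
\begin{enumerate}
\item $X$ is contractible and $6$-large.
\item Any two distinct vertices of $L(v)$ are adjacent.
\item If $u,v\in S_r$ are adjacent then $L(u)\cap L(v)\neq\emptyset$.
\end{enumerate}
\end{fact}

\subsection{Chains and filling functions}

We use finite oriented simplicial chains, and we put $[v_0,\dots,v_k]=0$
if a vertex is repeated. The coefficients lie in an abelian group with a
norm $|\cdot|$, that is, a symmetric subadditive function which vanishes
at $0$ and is positive elsewhere. The {\it mass} of
$y=\sum y_\sigma\sigma$ is $\|y\|=\sum|y_\sigma|$. By the vertices of $y$
we mean the vertices of the simplices $\sigma$ with $y_\sigma\neq 0$. A
homomorphism $R$ between groups of integral chains acts on chains with any
coefficients, and
\begin{equation}
\label{mass}
\|Ry\|\leq\sum|y_\sigma|\,\|R\sigma\|.
\end{equation}
In particular simplicial maps do not increase mass.

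If $x,v_0,\dots,v_k$ span a simplex we put
$x*[v_0,\dots,v_k]=[x,v_0,\dots,v_k]$. For such a simplex
$\sigma=[v_0,\dots,v_k]$ with $k\geq 1$ we have
$\partial(x*\sigma)=\sigma-x*\partial\sigma$.

The {\it filling function} $FV^{k+1}(v)$ of a contractible complex is the
supremum, over integral $k$-cycles $z$ with $\|z\|\leq v$, of the least
mass of an integral chain bounded by $z$. The {\it Dehn function}
$\delta^k$ is defined likewise, using volumes of cellular $k$-spheres and
$(k+1)$-balls.

\begin{fact}[see \cite{AWP}, \cite{Y}, \cite{ABDY}]
\label{dehn}
Let $G$ act geometrically on a contractible complex. The growth types of
$FV^{k+1}$ and $\delta^k$ for this complex are quasi-isometry invariants
of $G$. We have $\delta^2_G\preceq FV^3_G$, and
$\delta^k_G\simeq FV^{k+1}_G$ for $k\geq 3$.
\end{fact}

\subsection{Breadth-first search}
\label{bfs}

We well-order the vertices of $X$ sphere by sphere, starting with $o$.
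Once $S_{r-1}$ is ordered, the {\it father} $f(v)$ of a vertex $v\in S_r$
is the least element of $L(v)$. We then well-order $S_r$, after
$S_{r-1}$, so that $f(u)<f(v)$ implies $u<v$. By definition,
\begin{equation}
\label{least}
\text{if } v\in S_r,\ a\in S_{r-1} \text{ and } a<f(v),
\text{ then } a\not\sim v.
\end{equation}
The next lemma is due to Chepoi (\cite{C1}; see \cite{Po} for infinite
graphs). We include its short proof.

\begin{lem}
\label{father}
If $u\sim v$ and $u<v$ then $f(v)$ is equal or adjacent to $u$.
Consequently $f$ is a simplicial map from $S_r$ to $S_{r-1}$.
\end{lem}
\pf
We use induction on the distance $r$ from $o$ to $v$. If $u\in S_{r-1}$
then $u,f(v)\in L(v)$ and Fact \ref{basic} applies. Let $u\in S_r$, put
$a=f(u)$ and $b=f(v)$, and suppose that $b\not\sim u$. Then $a<b$, so
$r\geq 2$ and $a\not\sim v$. Choose $c\in L(u)\cap L(v)$. We have $a<b<c$,
and $c$ is adjacent to $a$ and $b$. By induction $f(c)$ is adjacent to $a$
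and $b$ as well. If $a\sim b$ then the cycle $(u,v,b,a)$ has no diagonal.
Otherwise the cycle $(u,v,b,f(c),a)$ has no diagonal. Both contradict Fact
\ref{basic}.

Thus for adjacent vertices $u<v$ of $S_r$ both fathers lie in $L(u)$, and
so they are equal or adjacent. Since $X$ is flag, $f$ is simplicial.
\done

\begin{lem}
\label{retract}
Let $1\leq T\leq r$. Define $P\colon B_r\to B_{r-T}$ to be the identity on
$B_{r-T}$ and $f^i$ on $S_{r-T+i}$, for $1\leq i\leq T$. Then $P$ is
simplicial, and there is a chain homotopy $H$ with
$\partial H+H\partial=\mathrm{id}-P$ which vanishes on $B_{r-T}$. For a
$k$-simplex $\sigma$, the chain $H\sigma$ has mass at most $T(k+1)$ and
its vertices lie within distance $T$ of $\sigma$.
\end{lem}
\pf
Let $T=1$, and let $v_0<\dots<v_k$ span a simplex of $B_r$. By Lemma
\ref{father} the vertices $v_0,\dots,v_i,Pv_i,\dots,Pv_k$ span a simplex
for every $i$. So $P$ is simplicial, and we take the prism operator
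$$
H[v_0,\dots,v_k]=-\sum_{i=0}^k(-1)^i[v_0,\dots,v_i,Pv_i,\dots,Pv_k].
$$
In general we compose $T$ such retractions and concatenate the homotopies.
\done

\section{Chains in combinatorial spheres}
\label{spheres}

In this section we show that a chain of dimension at least two in $S_r$
loses a definite part of its mass when it is pushed inwards, up to an
error controlled by its boundary. Everything rests on the following lemma.

\begin{lem}
\label{star}
Let $u,v$ be adjacent vertices of $S_r$ with $f(u)\neq f(v)$. Let $W$
consist of $u$, $v$ and their common neighbors in $S_r$. Then any two
vertices of $f(W)$ are equal or adjacent.
\end{lem}
\pf
We may assume that $f(u)<f(v)$. Put $a=f(u)$, so that $a\not\sim v$ by
(\ref{least}). For $w\in W$, Lemma \ref{father} gives
$$
f(w)\geq a\ \Longrightarrow\ f(w)\in L(u),
\qquad\qquad
f(w)\leq a\ \Longrightarrow\ w\sim a.
$$
Let $w,w'\in W$ be distinct. If $f(w),f(w')\geq a$ then both fathers lie
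in $L(u)$ and we are done. So let $f(w)<a$. Then $w$ is adjacent to $v$
and to $a$.

Suppose first that $f(w')\leq a$. Then $w'$ is also adjacent to $v$ and to
$a$. The cycle $(w,v,w',a)$ has a diagonal, hence $w\sim w'$, and Lemma
\ref{father} gives the claim.

Now suppose that $b=f(w')>a$. Then $a\sim b$, as both lie in $L(u)$, and
$a\not\sim w'$ by (\ref{least}). It suffices to show that $w\sim b$, for
then $f(w)$ and $b$ both lie in $L(w)$. Assume that $w\not\sim b$. If
$v\sim b$ then the cycle $(w,v,b,a)$ has no diagonal. So $v\not\sim b$; in
particular $w'\neq v$ and thus $w'\sim v$. If $w\sim w'$ then the cycle
$(w,w',b,a)$ has no diagonal. If $w\not\sim w'$ then the cycle
$(w,v,w',b,a)$ has no diagonal. This is a contradiction in every case.
\done

A {\it gallery} in $S_r$ is a finite sequence of simplices of $S_r$ in
which consecutive simplices have an edge in common. Each application of
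$f$ doubles the length of the galleries that are sent into one simplex.

\begin{lem}
\label{gallery}
Let $0\leq T\leq r$, and let $\sigma_1,\dots,\sigma_l$ be a gallery in
$S_r$ with $l\leq 2^T$. If $f^T$ is injective on each $\sigma_i$, then
$f^T(\sigma_1\cup\dots\cup\sigma_l)$ is contained in a simplex of
$S_{r-T}$.
\end{lem}
\pf
We use induction on $T$. The case $l=1$, and hence the case $T=0$, is
clear. If $l>1$, cut the gallery into two galleries with at most $2^{T-1}$
simplices each, and let $e$ be a common edge of the two simplices at the
cut. By induction $f^{T-1}$ maps the two parts into simplices $\alpha$ and
$\alpha'$ of $S_{r-T+1}$. Both contain the edge $f^{T-1}(e)$, whose
endpoints have different fathers. By Lemma \ref{star} and flagness,
$f(\alpha\cup\alpha')$ lies in a simplex.
\done

For integers $k\geq 2$ and $n\geq 3$ put
$$
T(k,n)=\lceil\log_2(34(k+1)\ln n)\rceil .
$$
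All probability spaces below are finite, and $\mathbb E$ denotes
expectation.

\begin{prop}
\label{contract}
Let $k\geq 2$, $n\geq 3$, $T=T(k,n)$ and $F=f^T$. Let $Y$ be a finite
subcomplex of $S_r$, where $r\geq T$. Suppose that $\dim X<n$, or that $Y$
has at most $n$ vertices. Then there is a random homomorphism of integral
chains $D\colon C_l(Y)\to C_{l+1}(S_{r-T})$, for $l=k-1,k$, such that:
\begin{enumerate}
\item for every simplex $\sigma$, either $D\sigma=0$ or
$D\sigma=x*F\sigma$ for a vertex $x$ of $F(Y)$;
\item $D=0$ with probability at least $2/3$;
\item the operator $R=F-\partial D-D\partial$ satisfies
$\mathbb E\|R\sigma\|\leq 3/4$ for every $k$-simplex $\sigma$ of $Y$.
\end{enumerate}
\end{prop}
\pf
Put $m=\lceil 8(k+1)\ln n\rceil$. Then
$4m+1\leq 32(k+1)\ln n+5\leq 2^T$.

Call a simplex of $Y$ {\it regular} if it has dimension at least one and
$F$ is injective on it. Form the graph whose vertices are the regular
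simplices, two of them being joined when they have an edge in common. For
regular $\sigma$ and an integer $\rho\geq 0$, let $\Delta_\rho(\sigma)$ be
the set of vertices of all $F(\tau)$, where $\tau$ is at distance at most
$\rho$ from $\sigma$ in this graph. Two simplices at distance at most $2m$
from $\sigma$ belong to a gallery of at most $4m+1$ regular simplices.
Hence, by Lemma \ref{gallery}, the set $\Delta_{2m}(\sigma)$ spans a
simplex. Under either of our hypotheses it follows that
$|\Delta_{2m}(\sigma)|\leq n$.

Choose, uniformly and independently, a number
$\rho\in\{1,3,\dots,2m-1\}$ and a linear order on the vertices of $F(Y)$
(unrelated to the order $<$). For regular $\sigma$ let $x_\sigma$ be the
first vertex of $\Delta_\rho(\sigma)$ in this order, and put
$D_1\sigma=x_\sigma*F\sigma$. Put $D_1\sigma=0$ for the other simplices,
and let $R_1=F-\partial D_1-D_1\partial$.

Let $\sigma$ be a regular $k$-simplex, with
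$\partial\sigma=\sum(-1)^i\tau_i$. Since $k\geq 2$, each face $\tau_i$ is
regular and has an edge in common with $\sigma$. Therefore
$$
\Delta_{\rho-1}(\sigma)\subset\Delta_\rho(\tau_i)\subset
\Delta_{\rho+1}(\sigma),
$$
and
$$
R_1\sigma=\sum_{i=0}^k(-1)^i
\bigl(x_\sigma*F\tau_i-x_{\tau_i}*F\tau_i\bigr).
$$
Thus $\|R_1\sigma\|\leq 2(k+1)$. If the first vertex of
$\Delta_{\rho+1}(\sigma)$ lies in $\Delta_{\rho-1}(\sigma)$, then it
equals $x_\sigma$ and every $x_{\tau_i}$, so that $R_1\sigma=0$. For a
given $\rho$ this event fails with probability
$$
1-\frac{|\Delta_{\rho-1}(\sigma)|}{|\Delta_{\rho+1}(\sigma)|}
\ \leq\ \ln|\Delta_{\rho+1}(\sigma)|-\ln|\Delta_{\rho-1}(\sigma)|.
$$
The sum of the right-hand sides over the $m$ values of $\rho$ telescopes,
and is at most $\ln n$. Hence
$$
\mathbb E\|R_1\sigma\|\leq 2(k+1)\frac{\ln n}{m}\leq\frac14 .
$$

Now let $\sigma$ be a $k$-simplex which is not regular. Two of its
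vertices have the same image, and a regular face must omit one of them. So
at most two $(k-1)$-faces are regular. As $F\sigma=0$ and $D_1\sigma=0$,
we get $\|R_1\sigma\|=\|D_1\partial\sigma\|\leq 2$.

Finally, let $D=D_1$ with probability $1/3$ and $D=0$ otherwise,
independently of the earlier choices. When $D=0$ we have $R=F$. So
$\mathbb E\|R\sigma\|$ is at most $\frac23+\frac13\cdot\frac14=\frac34$ if
$\sigma$ is regular, and at most $\frac13\cdot 2$ if it is not.
\done

\section{Isoperimetric inequalities for systolic complexes and groups}
\label{iso}

We now sweep a cycle to the base vertex, applying Proposition
\ref{contract} in every $T$-th sphere. Put
$$
C(k,n)=9k^2\,T(k,n).
$$

\begin{thm}
\label{main}
Let $X$ be a systolic complex, let $k\geq 2$ and $n\geq 3$, and let $z$ be
a $k$-cycle in $X$ with coefficients in a normed abelian group. Suppose
that $\dim X<n$, or that $z$ has at most $n$ vertices. Then
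$z=\partial c$ for a chain $c$ with $\|c\|\leq C(k,n)\|z\|$.
\end{thm}
\pf
Let $T=T(k,n)$ and $F=f^T$. Choose $N$ such that $z$ lies in $B_{NT}$.
Write $z=z_1+\dots+z_N$, where $z_j$ is the part of $z$ on the simplices
contained in $B_{jT}$ but not in $B_{(j-1)T}$. Let $P_j$ and $H_j$ be
given by Lemma \ref{retract} for $r=jT$. Then $P_j=F$ on $S_{jT}$, and
$P_jz_j$ lies in $S_{(j-1)T}$.

We construct $k$-chains $y_j$ in $S_{jT}$, for $j=N,N-1,\dots,0$, such
that
\begin{itemize}
\item $z^{(j)}=y_j+z_j+\dots+z_1$ is a cycle, and
\item every vertex of $y_j$ has the form $f^i(v)$, where $i\geq 0$ and $v$
is a vertex of $z$.
\end{itemize}
We start with $y_N=0$, so that $z^{(N)}=z$.

Let $y_j$ be given, with $j\geq 1$. The chains $z_i$ with $i<j$ have no
vertices in $S_{jT}$, so the equation $\partial z^{(j)}=0$ gives
\begin{equation}
\label{slice}
\partial y_j=-(\partial z_j)|_{S_{jT}},
\qquad\text{and hence}\qquad
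\|\partial y_j\|\leq(k+1)\|z_j\|.
\end{equation}
Here the restriction keeps the terms on simplices of $S_{jT}$.

A vertex has at most one iterated father in a given sphere, so $y_j$ has
no more vertices than $z$. Thus Proposition \ref{contract} applies to the
subcomplex $Y$ formed by the simplices of $y_j$ and their faces. Since
$Fy_j-\partial Dy_j=Ry_j+D\partial y_j$, it shows, together with
(\ref{mass}), that
$$
\mathbb E\|Fy_j-\partial Dy_j\|\leq
\tfrac34\|y_j\|+\tfrac13\|\partial y_j\|.
$$
Fix an outcome $D_j$ for which the norm is at most this bound. Define
\begin{equation}
\label{step}
y_{j-1}=Fy_j-\partial D_jy_j+P_jz_j,
\qquad
c_j=H_j(y_j+z_j)+D_jy_j.
\end{equation}
On $B_{(j-1)T}$ the operator $H_j$ is zero and $P_j$ is the identity.
Therefore
$$
\partial H_j(y_j+z_j)=\partial H_jz^{(j)}=z^{(j)}-P_jz^{(j)}
=y_j+z_j-Fy_j-P_jz_j,
$$
and so $\partial c_j=z^{(j)}-z^{(j-1)}$. In particular $z^{(j-1)}$ is a
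cycle. The vertices of $y_{j-1}$ have the required form by part 1 of
Proposition \ref{contract}. This completes the construction.

As $S_0$ is a point, $z^{(0)}=y_0=0$. Hence $c=c_1+\dots+c_N$ satisfies
$\partial c=z$. By (\ref{slice}), (\ref{step}) and the choice of $D_j$,
$$
\|y_{j-1}\|\leq\tfrac34\|y_j\|+\bigl(\tfrac{k+1}{3}+1\bigr)\|z_j\|
\leq\tfrac34\|y_j\|+k\|z_j\|.
$$
Summing over $j$ we obtain $\sum\|y_j\|\leq 4k\|z\|$. Since
$\|D_jy_j\|\leq\|y_j\|$, Lemma \ref{retract} now gives
$$
\|c\|\leq T(k+1)(4k+1)\|z\|+4k\|z\|\leq 9k^2\,T\,\|z\|.
$$
\done

\noindent{\it Remark.}
An integral $k$-cycle of mass $v$ has at most $(k+1)v$ vertices. So in an
arbitrary systolic complex it has a filling of mass $O(v\log\log v)$, with
a constant depending only on $k$.

\begin{cor}
\label{groups}
If $G$ is a systolic group then $FV^{k+1}_G$ and $\delta^k_G$ are linearly
bounded for every $k\geq 2$.
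\end{cor}
\pf
A complex with a cocompact action is finite dimensional. Apply Theorem
\ref{main} and Fact \ref{dehn}.
\done

The usual slicing argument turns Theorem \ref{main} into a statement about
homology at infinity.

\begin{thm}
\label{infty}
Let $X$ be a systolic complex of dimension less than $n$, where $n\geq 3$.
Let $k\geq 2$ and $C=C(k,n)$. Let $K$ be a set of vertices and let
$t\geq 0$ be an integer. Suppose that $z$ is a $k$-cycle with coefficients
in $\mathbb Z$ or $\mathbb Z/2$, whose vertices are at distance greater
than $t$ from $K$, and that
$$
\|z\|<\frac1C\Bigl(1+\frac1C\Bigr)^t .
$$
Then $z$ bounds a chain with no vertex in $K$.
\end{thm}
\pf
Let $V$ be the set of vertices of $z$, and let $c$ be a filling of $z$ of
least mass. For $i\geq 0$ let $c^i$ be the part of $c$ on the simplices
all of whose vertices are at distance at least $i$ from $V$. By minimality
of $c$ and Theorem \ref{main} we have $\|c^i\|\leq C\|\partial c^i\|$.

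Let $i\geq 1$, and call a $k$-simplex {\it far} if all its vertices are at
distance at least $i$ from $V$. The chain $\partial c^i$ is supported on
far simplices, while $z$ and $\partial(c-c^{i-1})$ vanish on them. Each
simplex of $c^{i-1}-c^i$ has a vertex at distance $i-1$ from $V$, so it
has at most one far face. Hence
$\|\partial c^i\|\leq\|c^{i-1}\|-\|c^i\|$, and so
$(1+1/C)\|c^i\|\leq\|c^{i-1}\|$. It follows that
$$
\|c^t\|\leq C\|z\|(1+1/C)^{-t}<1,
$$
that is, $c^t=0$. Thus all vertices of $c$ are within distance $t$ of $V$.
\done

\subsection{Examples and non-examples}

{\bf 1)} Theorem \ref{main} fails for $k=1$. The plane tiled by
equilateral triangles is systolic and its Dehn function is quadratic.

\medskip\noindent
{\bf 2)} The exponential bound in Theorem \ref{infty} cannot be replaced
by a superexponential one. For every $k\geq 2$ there is a systolic
pseudomanifold of dimension $k+1$ with a geometric group action
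(\cite{JS1}). Let $c_r$ be the sum, modulo $2$, of its $(k+1)$-simplices
contained in $B_r$. The cycle $\partial c_r$ lies in $S_r$ and its mass is
at most exponential in $r$. Since the complex is contractible and has
dimension $k+1$, the only filling of this cycle is $c_r$, which contains
the vertex $o$.

\medskip\noindent
{\bf 3)} A group of type $F_{k+1}$ for which $\delta^k$ or $FV^{k+1}$ is
superlinear, for some $k\geq 2$, is not quasi-isometric to a systolic
group. In particular, if a closed aspherical manifold has a systolic
fundamental group, then its universal cover satisfies linear isoperimetric
inequalities for cycles of all dimensions greater than one.

\medskip\noindent
{\bf Questions.}
Does Theorem \ref{A} hold with a constant independent of $d$\,?

Is every real cohomology class of degree at least three of a systolic
group bounded? If so, then closed aspherical manifolds of dimension above
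two with vanishing simplicial volume cannot have systolic fundamental
groups.

\section{$\ell^p$-cohomology of systolic groups}
\label{coh}

In this section chains and cochains are real. The $\ell^p$-cohomology of a
group acting geometrically on $X$ is the cohomology of the complex of
$\ell^p$ simplicial cochains of $X$. So Theorem \ref{D} is a special case
of the following.

\begin{thm}
\label{lp}
Let $X$ be a systolic complex whose vertices have bounded degree. There is
$p_0<\infty$ such that, for $p_0\leq p\leq\infty$ and $k\geq 2$, every
$(k+1)$-cocycle in $\ell^p$ is the coboundary of a $k$-cochain in
$\ell^p$.
\end{thm}
\pf
The complex $X$ is finite dimensional, so it is enough to treat one value
of $k$. Fix $n>\max\{\dim X,2\}$ and let $T=T(k,n)$. The spheres are
finite, so we may apply Proposition \ref{contract} to $Y=S_{jT}$, for
every $j\geq 1$. Let $\bar D$ and $\bar R$ be the expectations of $D$ and
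$R$, regarded as operators on chains in the union of these spheres. Then
$\bar R=F-\partial\bar D-\bar D\partial$ has $\ell^1$-norm at most $3/4$.

For an arbitrary $k$-chain $z=\sum z_j$, decomposed as in the proof of
Theorem \ref{main}, put
$$
Hz=\sum_jH_jz_j,
\qquad
Ez=\sum_j\Bigl(P_jz_j-\bar D\bigl((\partial z_j)|_{S_{jT}}\bigr)\Bigr),
$$
and define a linear map $h\colon C_k(X)\to C_{k+1}(X)$ by
$$
y=\sum_{i\geq 0}\bar R^{\,i}Ez,
\qquad
hz=H(y+z)+\bar Dy .
$$
The sum is finite because $\bar R$ moves chains towards $o$.

Let $z$ be a cycle, and run the construction (\ref{step}) with
$D_j=\bar D$. By (\ref{slice}) it reads $y_{j-1}=\bar Ry_j+Ez_j$. Hence
$\sum y_j=y$ and $\sum c_j=hz$, so that $\partial hz=z$.

The matrices of $H$, $E$, $\bar D$ and $\bar R$ have bounded entries,
which vanish for pairs of simplices more than a fixed distance apart.
Since the degrees are bounded, these operators are bounded on $\ell^q$ for
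all $1\leq q\leq\infty$. By the Riesz--Thorin theorem,
$$
\|\bar R\|_{\ell^q}\leq(3/4)^{1/q}\,\|\bar R\|_{\ell^\infty}^{1-1/q}.
$$
Thus there is $q_0>1$ such that $\|\bar R\|_{\ell^q}<1$ for
$1\leq q\leq q_0$. For these $q$ the map $h$ is bounded in the
$\ell^q$-norm.

Let $p_0$ be the exponent conjugate to $q_0$, let $p\geq p_0$, and let
$\varphi\in\ell^p$ be a $(k+1)$-cocycle. By duality, $\psi=\varphi\circ h$
is in $\ell^p$. For a $(k+1)$-simplex $\sigma$ the chain
$h\partial\sigma-\sigma$ is a cycle, and hence a boundary. Therefore
$\psi(\partial\sigma)=\varphi(h\partial\sigma)=\varphi(\sigma)$, which
means that $\varphi$ is the coboundary of $\psi$.
\done

\end{document}
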